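\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\wi}{\widetilde}

\newtheorem{pro}{Proposition}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{theo}[pro]{Theorem}
\newenvironment{rems}
{\par\medskip\refstepcounter{pro}\noindent{\bf Remarks \thepro}\par\smallskip}
{\par\hfill$\square$\par\smallskip}
\newcommand{\prooff}[1]{\par\medskip\noindent\textbf{#1}\par\smallskip\noindent}
\newcommand{\proof}{\prooff{Proof}}
\newcommand{\finp}{\par\hfill$\blacksquare$\par\medskip}

\title{On the Markov commutator of a Riemannian manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Markov kernels which commute with the heat semigroup of a closed Riemannian manifold, or which intertwine the heat semigroups of two such manifolds of the same dimension, up to an ideal of kernels that are negligible at high frequencies. What is left is a mixture of finite isometric correspondences. A converse to Sunada's theorem follows. If two heat semigroups are intertwined by a Markov kernel which is invertible on $L^2$, or if they are similar on $L^1$, then the manifolds have a common finite Riemannian covering. When the commensurator is discrete, each of these two properties holds exactly for Sunada pairs. For analytic metrics, similarity on a single $L^p$ with $p\neq2$ already forces the universal coverings to be isometric.
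\end{abstract}

{\small
\noindent\textbf{Keywords:} Markov commutator, Markov intertwining, Markovian similarity, isospectral manifolds, Sunada's theorem, Hecke hypergroup, ultrahyperbolic equation, tangent measures.
\par\smallskip
\noindent\textbf{MSC2020:} primary: 60J35, 58J53, secondary: 47D07, 58J35, 20N20, 28A75.
}

\section{Introduction}

This paper asks how much geometry is carried by a Markov intertwining. Miclo \cite{M1} started the study of the Markov commutator of a finite Markov kernel, that is, of the Markov kernels commuting with it. He related it to the hypergroup property of Bakry and Huet \cite{BH}, to the symmetries of the kernel, and to the intertwining relations of Diaconis and Fill \cite{DF}. We pursue this study for Laplacians of Riemannian manifolds, where positivity turns out to be far more restrictive than on finite sets.

\medskip
Scalars are real, and the Riemannian manifolds $M$, $M_1$, $M_2$ are smooth, compact, connected and without boundary. Let $P^{(i)}_t=\exp(t\Delta)$ be the heat semigroup of $M_i$. An \textbf{intertwiner} from $M_1$ to $M_2$ is a bounded operator $K:C(M_2)\to C(M_1)$ such that
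\begin{equation}\label{inter}
\forall\, t\geq0,\qquad P^{(1)}_tK=KP^{(2)}_t.
\end{equation}
We identify it with its signed kernel $K(y,dz)$, and call it a \textbf{Markov link} when this kernel is Markovian. The \textbf{Markov commutator} $\cK(M)$ is the convex semigroup of the Markov links from $M$ to itself. We will compare four relations between $M_1$ and $M_2$.

\smallskip\noindent
\textbf{Markov similarity}: some Markov link is an isomorphism from $L^2(M_2)$ onto $L^2(M_1)$.

\smallskip\noindent
\textbf{$L^p$-similarity}: some isomorphism between the Banach spaces $L^p(M_1)$ and $L^p(M_2)$ conjugates the two heat semigroups. For $p=2$ this is isospectrality.

\smallskip\noindent
\textbf{Commensurability}: $M_1$ and $M_2$ have a common finite Riemannian covering.

\smallskip\noindent
\textbf{Sunada pair}: $M_i$ is isometric to $H_i\backslash M$ for $i=1,2$, where $H_1$, $H_2$ are freely acting subgroups of a finite group $G$ of isometries of some $M$, and each conjugacy class of $G$ has as many elements in $H_1$ as in $H_2$.

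\medskip
Two notions on either side of Markov similarity are understood. If the link is only required to be one-to-one with dense range, it sees nothing but the spectrum: Miclo \cite{M2} showed that isospectral manifolds are always Markov-similar in such a weak sense. If the link is required to have a positive inverse, then the manifolds are isometric, by a theorem of Arendt, Biegert and ter Elst \cite{ABE}. Sunada's construction \cite{Su} lies in between. It produces isospectral manifolds which need not be isometric, and it comes with explicit intertwiners, the transplantations (see B\'erard \cite{Be}).

Write $M=\Gamma\backslash\wi M$, where $\wi M$ is the universal covering. The \textbf{commensurator} of $M$ is the group of the isometries $g$ of $\wi M$ such that $\Gamma\cap g\Gamma g^{-1}$ has finite index in $\Gamma$ and in $g\Gamma g^{-1}$. Here is the principal statement of the paper.

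\begin{theo}\label{main}
(i) If $M_1$ and $M_2$ are Markov-similar, or $L^1$-similar, then they are commensurable.

\noindent(ii) Suppose that the commensurator of $M_1$ is discrete. Then the following are equivalent: $M_1$ and $M_2$ are Markov-similar; they are $L^1$-similar; they form a Sunada pair.
\end{theo}

The hypothesis of (ii) holds whenever $\wi M_1$ has no non-zero Killing field. By Margulis' theorem \cite{Mar}, it also holds for all non-arithmetic hyperbolic manifolds. By (i), two simply connected manifolds which are Markov-similar or $L^1$-similar are isometric, although there are continuous isospectral families of simply connected manifolds (Schueth \cite{Sc}). On finite sets there is no such rigidity: irreducible generators which are similar as matrices are Markov-similar \cite{M2}.

\medskip
Theorem \ref{main} comes from a description of all intertwiners. Let $\cG$ be the space of germs of local isometries from $M_1$ to $M_2$, with its sheaf topology. A \textbf{correspondence} is a compact connected component $N$ of $\cG$. The source and target maps make $N$ a finite Riemannian covering of both $M_1$ and $M_2$. It defines the Markov link
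\[
T_N(y,\cdot):=\frac1{\deg(N\to M_1)}\ \sum_{g\in N,\ g\text{ a germ at }y}\delta_{g(y)}.
\]
Say that an intertwiner $K$ is \textbf{diffuse} if $K(y,\cdot)$ has no atom for almost every $y$.

\begin{theo}\label{structure}
Let $M_1$ and $M_2$ have the same dimension $n$. Every intertwiner $K$ can be written in a unique way as
\[
K=K_a+K_d,\qquad K_a=\sum_N c_NT_N,\qquad \sum_N|c_N|\leq\|K\|,
\]
where $N$ ranges over the correspondences and $K_d$ is a diffuse intertwiner. If $K$ is non-negative, so are $K_d$ and the $c_N$.
\end{theo}

We will see in Lemma \ref{ideal} that the diffuse intertwiners form an ideal. They are exactly those which are negligible at high frequencies, in the sense that $\|KP^{(2)}_t\|_{\HS}=o(\|P^{(2)}_t\|_{\HS})$ as $t\to0$, for the Hilbert--Schmidt norm. Modulo this ideal, the Markov commutator is therefore known.

\begin{cor}\label{commutator}
The elements of $\cK(M)$ without diffuse part form a simplex, which is stable under products. Its vertices are the $T_N$, and they are exactly the purely atomic extreme points of $\cK(M)$. They are indexed by the double cosets of $\Gamma$ in the commensurator. In particular, a hyperbolic manifold $M$ is arithmetic if and only if $\cK(M)$ has infinitely many purely atomic extreme points.
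\end{cor}

The $T_N$ are the classical Hecke operators, which multiply as a double coset hypergroup. Theorem \ref{structure} also characterizes $L^1$-similarity with no assumption on the commensurator.

\begin{pro}\label{transplant}
The manifolds $M_1$ and $M_2$ are $L^1$-similar if and only if some finite linear combination of the $T_N$ is an isomorphism from $C(M_2)$ onto $C(M_1)$. In this case their Hodge Laplacians are isospectral in every degree.
\end{pro}

For $1<p<\infty$, an operator on $L^p$ need not be given by a kernel of measures, and atoms no longer make sense. Part of the rigidity survives nevertheless.

\begin{theo}\label{Lp}
Let $M_1$ and $M_2$ be real-analytic and $L^p$-similar for some $p\in(1,\infty)\setminus\{2\}$. Then $\wi M_1$ and $\wi M_2$ are isometric. If moreover the isometry group of $\wi M_1$ is discrete, or if $M_1$ is locally symmetric of non-compact type, then $M_1$ and $M_2$ are commensurable.
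\end{theo}

Gordon \cite{Go} found isospectral nilmanifolds which are not locally isometric. Lubotzky, Samuels and Vishne \cite{LSV} found isospectral locally symmetric spaces which are not commensurable. By Theorems \ref{main} and \ref{Lp}, these pairs are $L^p$-similar for $p=2$ only, and they are not Markov-similar.

\medskip
Besides \cite{ABE,M2}, the closest earlier results known to us are those of Pesce and of Zelditch. Pesce \cite{Pe} proved a generic converse to Sunada's theorem, in which the common covering and the group are given in advance. Here they have to be produced. Zelditch \cite{Ze} studied intertwining operators which are Fourier integral operators, whereas we assume no regularity. The splitting of an operator on $L^1$ into atomic and diffuse parts goes back to Kalton \cite{Ka}. As in \cite{BH,M1}, we read \eqref{inter} as a wave equation for the kernel. For $n\geq2$ this equation is ultrahyperbolic, and our use of it is inspired by \'Asgeirsson's mean value theorem \cite{As}.

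\begin{rems}
(a) We do not know whether the equivalences of Theorem \ref{main} (ii) persist for a non-discrete commensurator, nor whether analyticity is needed in Theorem \ref{Lp}.

\smallskip
(b) A diffuse kernel can have atoms at exceptional points. On the two-dimensional sphere, the average over the rotations about an axis is diffuse, but it is a Dirac mass at each pole. For this reason Theorem \ref{structure} does not decide the generalized hypergroup property of \cite{M1}, which concerns a single row $K(x_0,\cdot)$.
\end{rems}

Section 2 contains the proofs of Theorem \ref{structure} and Corollary \ref{commutator}. Proposition \ref{transplant} and Theorem \ref{main} are deduced in Section 3. Section 4 treats Theorem \ref{Lp} by a separate argument.

\section{General properties}

We begin with some reductions. The ranges of the $P_t$, $t>0$, on $L^\infty$ have a union which is dense in the space of continuous functions. Their ranges on finite measures have a union which is dense in $L^1$. So a bounded operator between $L^\infty$ spaces satisfying \eqref{inter} restricts to an intertwiner, and the adjoint of an intertwiner maps $L^1(M_1)$ into $L^1(M_2)$. It follows that \emph{$L^1$-similarity is equivalent to the existence of an invertible intertwiner}. Also, a Markov link sends the volume of $M_1$ to an invariant measure, hence to a multiple of the volume of $M_2$. It is therefore bounded on every $L^p$.

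\medskip
In the rest of this section $M_1$ and $M_2$ have dimension $n$, and $K$ is an intertwiner. Fix $R>0$ smaller than both injectivity radii. The Riemannian measures are written $dy$ and $dz$, and $C$, $c$ denote positive constants. Consider the signed measure
\[
\kappa(dy,dz):=dy\,K(y,dz)
\]
on $M_1\times M_2$. The first marginal of $|\kappa|$ is at most $\|K\|\,dy$. Its second marginal is absolutely continuous, because the adjoint of $K$ preserves $L^1$. With $\Box:=\Delta_y-\Delta_z$, we have
\begin{equation}\label{wave}
\forall\, F\in C^\infty(M_1\times M_2),\qquad \int\Box F\,d\kappa=0.
\end{equation}
For a tensor product $F$ this is the derivative of \eqref{inter} at $t=0$, and the general case follows by density.

The proof of Theorem \ref{structure} has three steps. We first examine the mass that $\kappa$ can give to a smooth graph. We then show that near a typical atom $\kappa$ looks like the graph of a linear isometry. Finally we transport this infinitesimal information along geodesics.

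\begin{lem}\label{graph}
Let $g$ be a smooth map from a connected open set $V\subset M_1$ to $M_2$, and put $m(y):=K(y,\{g(y)\})$.

\noindent(i) For almost every $y$ such that $m(y)\neq0$, the differential $dg_y$ is an isometry.

\noindent(ii) If $g$ is a local isometry, then $m$ is almost everywhere constant.
\end{lem}
\proof
Both assertions are local, so we may assume that $g(V)$ lies in a chart with coordinates $x_1,\dots,x_n$. Put $g_j:=x_j\circ g$ and $D_j(y,z):=g_j(y)-x_j(z)$. The graph of $g$ is $\{D=0\}$, and the restriction of $\kappa$ to it is the image of $m(y)\,dy$. Let $f\in C_c^\infty(V)$, and let $B$ be smooth and supported near $0\in\RR^n$. For $F:=f(y)B(D)$ we have
\[
\Box F=B\,\Delta f+\sum_j\partial_jB\,\big(2\langle\nabla f,\nabla g_j\rangle+f\,\Box D_j\big)+f\sum_{j,k}\partial_j\partial_kB\;Q_{jk},
\]
where $Q_{jk}(y,z):=\langle\nabla g_j,\nabla g_k\rangle(y)-\langle\nabla x_j,\nabla x_k\rangle(z)$. Fix $\chi\in C_c^\infty(\RR^n)$ equal to $1$ near $0$.

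(i) Take $B(D)=D_jD_k\,\chi(D/\eps)$. As $\eps\to0$, $\Box F$ stays bounded and converges pointwise to $2fQ_{jk}\mathbf 1_{\{D=0\}}$. By \eqref{wave}, $Q_{jk}(y,g(y))\,m(y)=0$ almost everywhere. The vanishing of all the $Q_{jk}(y,g(y))$ means that the transpose of $dg_y$ is an isometry.

(ii) Now $Q_{jk}=O(|D|)$. Take $B(D)=D_j\,\chi(D/\eps)$. Again $\Box F$ stays bounded, and it tends to $0$ off the graph. On the graph, $\Box D_j=\Delta g_j+(\Delta x_j)\circ g=2\Delta g_j$, so that $\Box F=2\,\mathrm{div}(f\nabla g_j)$. Every vector field $Z$ with compact support in $V$ is a sum of fields of the form $f\nabla g_j$. Hence $\int m\,\mathrm{div}Z\,dy=0$ for all such $Z$, and $m$ is constant.
\finp

The constant in (ii) is called the \textbf{weight} of $g$ and is denoted by $c(g)$. It is a locally constant function on $\cG$.

Given $(y,z)\in M_1\times M_2$, restrict $\kappa$ to $B(y,R)\times B(z,R)$, take its image by the map
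\[
(y',z')\mapsto(v,w):=\eps^{-1}(\exp_y^{-1}y',\exp_z^{-1}z'),
\]
and multiply by $\eps^{-n}$. This defines a measure $\kappa_\eps$ on $T_yM_1\times T_zM_2$. For a linear isometry $A:T_yM_1\to T_zM_2$, let $\ell_A$ be the image of the Lebesgue measure by $v\mapsto(v,Av)$. Say that $(y,z)$ is \textbf{regular} if $a:=K(y,\{z\})\neq0$ and if, for some such $A$, we have $\kappa_\eps\to a\,\ell_A$ and $|\kappa_\eps|\to|a|\,\ell_A$ vaguely along a sequence $\eps\to0$.

\begin{lem}\label{blowup}
For $|\kappa|$-almost every $(y,z)$ such that $K(y,\{z\})\neq0$, the point $(y,z)$ is regular.
\end{lem}
\proof
Recall that the tangent measures of a Radon measure at a point are the non-zero vague limits of positive multiples of its dilations about this point. We use a theorem of Preiss (\cite{Pr}, see \cite[Theorem 14.16]{Mat}): at almost every point, if $\nu$ is a tangent measure and $q$ is in its support, then the translate of $\nu$ by $-q$ is again a tangent measure.

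Working in charts, choose $(y,z)$ at which this holds for $|\kappa|$, and which is a Lebesgue point of the sign $\sigma:=d\kappa/d|\kappa|$. Suppose that $a:=K(y,\{z\})\neq0$. Since $|\kappa_\eps|(\{|v|\leq\rho\})\leq C\rho^n$, every sequence $\eps\to0$ has a subsequence along which $|\kappa_\eps|$ converges vaguely to some $\nu$. Then $\kappa_\eps\to\sigma(y,z)\nu$.

Let $f\in C_c(T_zM_2)$ and $f_\eps:=f(\eps^{-1}\exp_z^{-1}(\cdot))$. For $t>0$, \eqref{inter} gives
\begin{equation}\label{twoways}
\int p^{(1)}_{\eps^2t}(y,y')f_\eps(z')\,\kappa(dy',dz')=\int P^{(2)}_{\eps^2t}f_\eps(z')\,K(y,dz'),
\end{equation}
where $p^{(i)}_t$ is the heat kernel. This kernel obeys a Gaussian upper bound, and $\eps^np_{\eps^2t}(y,\exp_y\eps v)$ converges locally uniformly to $\gamma_t(v):=(4\pi t)^{-n/2}e^{-|v|^2/4t}$. So the left side of \eqref{twoways} tends to $\sigma(y,z)\int\gamma_t(v)f(w)\,d\nu$, the tails being controlled by the first marginal of $|\kappa|$. On the right side, the integrand is bounded, it tends to $0$ for $z'\neq z$, and it tends to $\int\gamma_tf$ for $z'=z$. Therefore $\sigma(y,z)a=|a|$ and
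\[
\forall\, t>0,\qquad\int\gamma_t(v)f(w)\,\nu(dv,dw)=|a|\int\gamma_t(w)f(w)\,dw.
\]
By injectivity of the Laplace transform, the image of $\nu$ by $(v,w)\mapsto(|v|,w)$ is the image of $|a|\,dw$ by $w\mapsto(|w|,w)$. Thus $\nu$ is carried by the cone $\{|v|=|w|\}$, and its second marginal is $|a|\,dw$.

In particular no such limit $\nu$ vanishes. Every tangent measure of $|\kappa|$ at $(y,z)$ is then a multiple of one of these limits, and so is carried by the cone. By Preiss' theorem, any two points $(v,w)$, $(v',w')$ of the support of $\nu$ satisfy $|v-v'|=|w-w'|$. As this support lies in the cone and projects onto $T_zM_2$, it is the graph of a linear isometry $A$. The second marginal then gives $\nu=|a|\,\ell_A$.
\finp

\begin{lem}\label{propagation}
Let $(y,z)$ be regular, with $a$ and $A$ as above. Then $g:=\exp_z\circ A\circ\exp_y^{-1}$ is a Riemannian isometry from $B(y,R)$ onto $B(z,R)$, and $c(g)=a$.
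\end{lem}
\proof
Let $(r,\omega)$ and $(s,\omega')$ be polar coordinates around $y$ and $z$. Write the volume elements as $J_1(r,\omega)\,dr\,d\omega$ and $J_2(s,\omega')\,ds\,d\omega'$, so that $\Delta r=\partial_r\log J_1$ and $\Delta s=\partial_s\log J_2$. Because $|\nabla r|=|\nabla s|=1$, no second derivative of $B$ appears in the identity
\begin{equation}\label{eikonal}
\Box\big(B(r-s)f\big)=B(r-s)\,\Box f+B'(r-s)\big[2(\partial_r+\partial_s)f+(\Delta r+\Delta s)f\big].
\end{equation}
For any smooth function $b$ of the angles, the bracket vanishes when $f$ is
\[
\alpha:=b(\omega,\omega')\,(J_1J_2)^{-1/2}.
\]

Choose $\beta\in C_c^\infty((-1,1))$ with $\beta'(0)=1$. Choose a smooth $\chi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and $\zeta\in C_c^\infty([0,R))$ constant near $0$. For $\theta\in(0,1/2)$ and small $\eps$, apply \eqref{wave} to
\[
F:=\theta\eps\,\beta\Big(\frac{r-s}{\theta\eps}\Big)f,\qquad f:=\chi(r/\eps)\,\zeta(r)\,\alpha.
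\]
On the support of $F$ we have $r\geq\eps$ and $r/2\leq s\leq 2r$. So $F$ is smooth, and $|\Box f|\leq Cr^{-n-1}$ there, with $C$ independent of $\theta$ and $\eps$. By the bound on the first marginal of $|\kappa|$, the first term of \eqref{eikonal} contributes at most $C\theta\eps\int_\eps^Rr^{-2}\,dr\leq C\theta$. Hence
\begin{equation}\label{flux}
\bigg|\int\beta'\Big(\frac{r-s}{\theta\eps}\Big)\Big[\zeta(0)\,\eps^{-1}\chi'(r/\eps)+\zeta'(r)\Big]\alpha\,d\kappa\bigg|\leq C\theta.
\end{equation}

Keep $\theta$ fixed, and let $\eps\to0$ along the sequence for which $\kappa_\eps\to a\,\ell_A$. The first part of the integral equals
\[
\zeta(0)\int\beta'\Big(\frac{|v|-|w|}\theta\Big)\chi'(|v|)\,\eps^{n-1}\alpha\,d\kappa_\eps.
\]
On the compact support of the integrand, $\eps^{n-1}\alpha$ converges uniformly to $b\,(|v||w|)^{-(n-1)/2}$. So this part tends to $a\,\zeta(0)\int b(\omega,A\omega)\,d\omega$. By dominated convergence, the second part tends to $\int_{\{r=s\}}\zeta'(r)\,\alpha\,d\kappa$. Neither limit depends on $\theta$, so \eqref{flux} yields
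\[
\int_{\{r=s\}}\zeta'(r)\,b(\omega,\omega')\,(J_1J_2)^{-1/2}\,d\kappa=a\int_0^R\!\!\int\zeta'(r)\,b(\omega,A\omega)\,d\omega\,dr.
\]

Here $b$ is arbitrary, and so is $\zeta'\in C_c^\infty((0,R))$. Thus the restriction of $\kappa$ to $\{0<r=s<R\}$ is carried by the graph of $g$, and for almost every $y'=(r,\omega)$,
\[
K(y',\{g(y')\})=a\,\big(J_2(r,A\omega)/J_1(r,\omega)\big)^{1/2}\neq0.
\]
By Lemma \ref{graph} (i), $dg$ is isometric almost everywhere, hence everywhere. Then $J_2(r,A\omega)=J_1(r,\omega)$ and $c(g)=a$.
\finp

We will use repeatedly that two distinct local isometries on a connected open set agree only on a null set. Indeed, at a density point of the set where they agree, they have the same value and the same differential.

\prooff{Proof of Theorem \ref{structure}}
Let $g$ be a germ at $y$ with $c(g)\neq0$, represented on a small ball. On its graph, $|\kappa|$ is the image of $|c(g)|\,dy$. By Lemma \ref{blowup} there is $y'$, as close to $y$ as we wish, such that $(y',g(y'))$ is regular. The limit $|a|\,\ell_A$ at this point dominates $|c(g)|\,\ell_{dg_{y'}}$, so $A=dg_{y'}$. By Lemma \ref{propagation}, $g$ extends to a local isometry on $B(y',R)$, hence on $B(y,R/2)$. The extension has the same weight.

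Consequently the open set $\{c\neq0\}\subset\cG$ is a covering space of $M_1$. The extensions of distinct germs at $y$ take distinct values almost everywhere, whence
\[
\sum_{g\text{ a germ at }y}|c(g)|\leq\|K\|.
\]
The weight is constant on each component $N$ of $\{c\neq0\}$. So $N$ has finite degree and is a correspondence, and there are countably many such components. Let $c_N$ be the weight of $N$ multiplied by its degree over $M_1$. Then $\sum|c_N|\leq\|K\|$. Each $T_N$ is an intertwiner, since pulling back by a Riemannian covering and averaging over its fibres both commute with the Laplacians. So $K_a:=\sum c_NT_N$ is an intertwiner too.

By Lemmas \ref{blowup} and \ref{propagation}, for almost every $y$ each atom of $K(y,\cdot)$ is of the form $g(y)$ with $c(g)\neq0$. Discarding countably many null sets, these points $g(y)$ are distinct and have masses $c(g)$. Thus $K_a(y,\cdot)$ is the atomic part of $K(y,\cdot)$ for almost every $y$, and $K_d:=K-K_a$ is diffuse. In any decomposition of the stated form, $c_N/\deg(N\to M_1)$ must be the weight of $N$, which gives uniqueness. If $K\geq0$, then the $c_N$ are non-negative, and $K_d(y,\cdot)\geq0$ for almost every $y$, hence for all $y$ by continuity.
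\finp

\begin{lem}\label{ideal}
(i) We have
\[
\lim_{t\to0}\,(8\pi t)^{n/2}\|KP^{(2)}_t\|_{\HS}^2=\int_{M_1}\sum_zK(y,\{z\})^2\,dy.
\]
(ii) If $K'$ is an intertwiner from $M_2$ to a third manifold of dimension $n$, then $(KK')_a=K_aK'_a$.
\end{lem}
\proof
(i) The squared norm equals $\int dy\iint p^{(2)}_{2t}(z,z')\,K(y,dz)K(y,dz')$. The function $(8\pi t)^{n/2}p^{(2)}_{2t}$ is bounded and converges to the indicator of the diagonal.

(ii) Write $KK'=K_aK_a'+K_dK'_a+KK'_d$. The first term is purely atomic. The second is diffuse, because for each $x$ there are only countably many $z$ with $K_a'(z,\{x\})\neq0$. For the third, the set of the $z$ for which $K'_d(z,\cdot)$ has an atom is null. As the second marginal of $|\kappa|$ is absolutely continuous, $|K|(y,\cdot)$ does not charge this set for almost every $y$. So the third term is diffuse as well.
\finp

Correspondences can be described in terms of the groups $\Gamma_i$, where $M_i=\Gamma_i\backslash\wi M_i$. A correspondence lifts to an isometry $g:\wi M_1\to\wi M_2$ such that $g\Gamma_1g^{-1}\cap\Gamma_2$ has finite index in both groups. Conversely, the germs induced by such a $g$ form a correspondence. Two isometries give the same correspondence exactly when they lie in the same double coset $\Gamma_2\,g\,\Gamma_1$.

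\prooff{Proof of Corollary \ref{commutator}}
By Theorem \ref{structure}, the elements of $\cK(M)$ without diffuse part are the countable convex combinations of the $T_N$, with unique coefficients. They are the purely atomic elements, so they are stable under products. They also form a face of $\cK(M)$, since a measure dominated by a purely atomic one is purely atomic. Hence the purely atomic extreme points are the $T_N$.

Each double coset of $\Gamma$ in the commensurator is a finite union of cosets. So there are infinitely many $T_N$ exactly when $\Gamma$ has infinite index in its commensurator. For a hyperbolic manifold this is equivalent to arithmeticity, by Margulis' theorem \cite[Chapter IX]{Mar}.
\finp

\section{On the converse of Sunada's theorem}

A similarity on any $L^p$ maps eigenspaces onto eigenspaces. So manifolds which are similar in any of our senses are isospectral, and they have the same dimension $n$ and the same volume. The previous section therefore applies to them.

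\prooff{Proof of Proposition \ref{transplant}}
An invertible combination of the $T_N$ is an invertible intertwiner, so it gives $L^1$-similarity. Conversely, let $K$ be an intertwiner with inverse $K'$. By Lemma \ref{ideal} (ii),
\begin{equation}\label{inverse}
K_aK'_a=I\qquad\text{and}\qquad K'_aK_a=I.
\end{equation}
The series $\sum c_NT_N$ converges in norm to the invertible operator $K_a$. Its partial sums are therefore eventually invertible.

For a continuous $k$-form $\omega$ on $M_2$, put
\[
K^{[k]}\omega(y):=\sum_{g\text{ a germ at }y}c(g)\,(g^*\omega)(y).
\]
This is a bounded operator. It intertwines the Hodge heat semigroups, because the contribution of each correspondence does. Let $c'$ denote the weights of $K'$. Since distinct germs differ almost everywhere, \eqref{inverse} says that $\sum_{g'\circ g=g''}c(g)c'(g')$ is $1$ when $g''$ is a germ of the identity and $0$ otherwise, and likewise in the other order. So $K'^{[k]}$ is the inverse of $K^{[k]}$, and the eigenspaces correspond.
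\finp

\prooff{Proof of Theorem \ref{main}}
(i) For $L^1$-similarity, \eqref{inverse} shows that $K_a\neq0$, so a correspondence exists. Now let $K$ be a Markov link which is invertible on $L^2$. Then
\[
\|KP^{(2)}_t\|_{\HS}^2\geq c\,\|P^{(2)}_t\|_{\HS}^2\geq c'\,t^{-n/2}.
\]
By Lemma \ref{ideal} (i), $K$ is not diffuse. Again $K_a\neq0$.

\smallskip
(ii) We first fix some notation. Let $G$ be a finite group of isometries of $M$, and let $M_i=H_i\backslash M$. The group algebra $\RR[G]$ acts on functions on $M$. For almost every $x$ the points $gx$, $g\in G$, are distinct. Hence a non-zero element of $\RR[G]$ acts as an intertwiner which is not diffuse, and in particular is not zero.

Let $e_i:=|H_i|^{-1}\sum_{h\in H_i}h$. Functions on $M_i$ are identified with the range of $e_i$. The homomorphisms of right $G$-modules from $e_2\RR[G]$ to $e_1\RR[G]$ are the left multiplications by the elements
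\[
A=\sum_{g\in G}x_g\,e_1ge_2,\qquad x\in\RR^G.
\]
The character of $e_i\RR[G]$ on a conjugacy class $O$ is $|G|\,|O\cap H_i|/(|O|\,|H_i|)$. So Sunada's condition holds if and only if one of these homomorphisms is bijective.

Suppose that Sunada's condition holds. The determinant of the homomorphism is then a non-zero homogeneous polynomial in $x$. It does not vanish at some probability vector $x$. The corresponding $A$ is a Markov link. Its inverse belongs to $e_2\RR[G]e_1$, and so is bounded on every $L^p$. Thus a Sunada pair is both Markov-similar and $L^1$-similar.

Conversely, let $K$ be either an invertible intertwiner or a Markov link invertible on $L^2$. By (i), we can identify $\wi M_2$ with $\wi M_1$ in such a way that $\Gamma_1\cap\Gamma_2$ has finite index in $\Gamma_1$ and $\Gamma_2$. These two groups then have the same commensurator $\Lambda$. It is discrete and the $\Gamma_i$ are cocompact, so they have finite index in $\Lambda$. Let $\Gamma\subset\Gamma_1\cap\Gamma_2$ be a normal subgroup of finite index of $\Lambda$, and put
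\[
M:=\Gamma\backslash\wi M_1,\qquad G:=\Lambda/\Gamma,\qquad H_i:=\Gamma_i/\Gamma.
\]
Then $M_i=H_i\backslash M$, and $|H_1|=|H_2|$ because the volumes agree. Every correspondence comes from an element of $\Lambda$, so every $T_N$ is of the form $e_1ge_2$. Hence $K_a$ is an element $A$ of $e_1\RR[G]e_2$. The two modules have the same dimension, so it remains to show that $b\in e_2\RR[G]$ and $Ab=0$ imply $b=0$.

If $K$ is an invertible intertwiner, this follows from \eqref{inverse}. Otherwise, view $b$ as an intertwiner from $M_2$ to $M$, and let $P_t$ be the heat semigroup of $M$. Since $Kb=K_db$, Lemma \ref{ideal} (i) gives
\[
c\,\|bP_t\|_{\HS}\leq\|KbP_t\|_{\HS}=\|K_dP^{(2)}_tb\|_{\HS}\leq C\,\|K_dP^{(2)}_t\|_{\HS}=o(t^{-n/4}).
\]
By the same lemma $b$ is diffuse, so $b=0$.
\finp

\section{On similarity in $L^p$}

Let $S:L^p(M_1)\to L^p(M_2)$ be an isomorphism conjugating the heat semigroups. Replacing $S$ by the inverse of its adjoint if necessary, we assume that $1<p<2$. The manifolds have the same dimension $n$, and $R$ is as in Section 2.

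The atoms will be replaced by the points where the kernel of $S$, localized at frequency $1/h$, is large. We will show that a positive proportion of the pairs of such points lie near the closed set
\[
\cC:=\big\{((y,z),(y',z'))\in(M_1\times M_2)^2\,:\,R/2\leq d(y,y')=d(z,z')\leq3R/4\big\}.
\]

For $\psi\in C_c^\infty((0,\infty))$ and $h\in(0,1]$, put $\psi_h:=\psi(h\sqrt{-\Delta})$ on either manifold. We use two standard consequences of the Hadamard parametrix (see \cite{So}). For every $k$, and uniformly in $t\in[R/2,3R/4]$,
\begin{align}
|\psi_h(y,y')|&\leq C_k\,h^{-n}\,\big(1+d(y,y')/h\big)^{-k},\label{bump}\\
\big|\big(\psi_h\cos(t\sqrt{-\Delta})\big)(y,y')\big|&\leq C_k\,h^{-(n+1)/2}\,\big(1+|d(y,y')-t|/h\big)^{-k}.\label{front}
\end{align}
Fix such a $\psi\neq0$, and another such function $\phi$ with $0\leq\phi\leq1$ and $\phi=1$ on the support of $\psi$. Define $u_h$ on $M_1\times M_2$ by
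\[
u_h(y,\cdot):=h^n\,S[\psi_h(y,\cdot)].
\]
It is a finite sum of tensor products of two eigenfunctions with the same eigenvalue $-\lambda^2$, where $h\lambda$ is in the support of $\psi$. In particular $\Box u_h=0$. We claim that for small $h$,
\begin{equation}\label{sizes}
\sup_y\int|u_h(y,z)|^p\,dz\leq Ch^n,\qquad|u_h|\leq C,\qquad ch^n\leq\|u_h\|_2^2\leq Ch^n.
\end{equation}
The first bound follows from \eqref{bump} and the boundedness of $S$. The second follows from the first, from $u_h(y,\cdot)=\phi_h[u_h(y,\cdot)]$ and from H\"older's inequality. Together they give $\|u_h\|_2^2\leq Ch^n$, that is, $\|S\psi_h\|_{\HS}^2\leq Ch^{-n}$. The same bound holds for $S^{-1}$. By Weyl's law,
\[
ch^{-n}\leq\mathrm{Tr}(\psi_h^2)\leq\|S^{-1}\psi_h\|_{\HS}\,\|S\psi_h\|_{\HS},
\]
which gives the lower bound in \eqref{sizes}.

For $\eps>0$, let $E_h:=\{|u_h|\geq\eps\}$ and $m_h:=h^{-n}\mathbf 1_{E_h}\,dy\,dz$. By \eqref{sizes}, the first marginal of $m_h$ is at most $C\eps^{-p}\,dy$.

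\begin{lem}\label{incidence}
If $\eps$ is small enough, every weak limit point $m$ of $m_h$ as $h\to0$ satisfies $(m\otimes m)(\cC)>0$.
\end{lem}
\proof
Let $\rho$ be a smooth probability density supported in $[R/2,3R/4]$. Let $W^{(i)}_t$ be the operator $\phi_h\cos(t\sqrt{-\Delta})$ on $M_i$, and put
\[
\Pi:=\int\rho(t)\,W^{(1)}_t\otimes W^{(2)}_t\,dt.
\]
This is a contraction of $L^2(M_1\times M_2)$. It multiplies the component of $u_h$ of frequency $\lambda$ by $\int\rho(t)\cos^2(t\lambda)\,dt$, which tends to $1/2$ as $\lambda\to\infty$. So $\langle\Pi u_h,u_h\rangle\geq\|u_h\|_2^2/3$ for small $h$.

Let $f_h:=u_h\mathbf 1_{E_h}$. By \eqref{sizes}, $\|u_h-f_h\|_2^2\leq C\eps^{2-p}h^n$. As $p<2$, we can fix $\eps$ so small that
\[
\langle\Pi f_h,f_h\rangle\geq ch^n.
\]
On the other hand, \eqref{front} shows that the kernel of $\Pi$ is bounded by $Ch^{-n}$. It also shows that, outside any closed neighbourhood $O$ of $\cC$, this kernel is smaller than any power of $h$. Since $|f_h|\leq C\mathbf 1_{E_h}$, we get
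\[
ch^n\leq Ch^n\,(m_h\otimes m_h)(O)+o(h^n),
\]
with $c$ and $C$ independent of $O$. Let $h\to0$, and then let $O$ decrease to $\cC$.
\finp

\begin{lem}\label{rigid}
Let the metrics be analytic. Let $m$ be a finite measure on $M_1\times M_2$ with absolutely continuous first marginal, such that $(m\otimes m)(\cC)>0$. Then $m$ charges the graph of a local isometry.
\end{lem}
\proof
In this proof, a graph means the graph of an analytic diffeomorphism between connected open subsets of $M_1$ and $M_2$. Write $m=m'+m''$, where $m'$ is carried by countably many graphs and $m''$ charges no graph. For $q\in M_1\times M_2$, let $\cC_q:=\{q':(q,q')\in\cC\}$.

We first show that $(m''\otimes m)(\cC)=0$. Otherwise $\int m(\cC_q)^n\,m''(dq)>0$. This means that the set of the $(q,q_1,\dots,q_n)$ with $q\in\cC_{q_1}\cap\dots\cap\cC_{q_n}$ has positive measure for $m''\otimes m^{\otimes n}$. Write $q=(y,z)$ and $q_j=(y_j,z_j)$. For fixed $y$ and almost all $y_1,\dots,y_n$ in $B(y,R)$, the directions from $y$ to the $y_j$ are linearly independent. By Fubini's theorem we can therefore fix $q_1,\dots,q_n$ so that, with
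\[
F_1:=\big(d(\cdot,y_j)\big)_{1\leq j\leq n},\qquad F_2:=\big(d(\cdot,z_j)\big)_{1\leq j\leq n},
\]
the measure $m''$ charges the set $Z$ of the $(y,z)\in\bigcap_j\cC_{q_j}$ such that $F_1$ is a local diffeomorphism at $y$.

On $Z$ we have $F_1(y)=F_2(z)$. By Sard's theorem the critical values of $F_2$ form a null set, and so do the regular points of $F_1$ which are sent to them. Hence, up to an $m''$-null set, $Z$ is covered by countably many graphs of maps $F_2^{-1}\circ F_1$. This contradicts the definition of $m''$.

As $\cC$ is symmetric, it follows that $(m'\otimes m')(\cC)>0$. So there are two analytic diffeomorphisms $g$ and $g'$, whose graphs are charged by $m$, such that
\[
d(y,y')=d(g(y),g'(y'))\in(0,R)
\]
on a set of pairs $(y,y')$ of positive volume. By analyticity this identity holds on a non-empty open set $V\times V'$. Differentiate it in $y$. The transpose of $dg_y$ sends the unit vector pointing from $g(y)$ to $g'(y')$ to a unit vector. As $y'$ ranges over $V'$, the former vectors fill an open subset of the unit sphere. So $dg_y$ is an isometry for $y\in V$, and by analyticity on the whole domain of $g$.
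\finp

\prooff{Proof of Theorem \ref{Lp}}
Lemmas \ref{incidence} and \ref{rigid} provide a limit $m$ and a local isometry $g$ whose graph is charged by $m$. A local isometry between complete, simply connected, analytic manifolds extends to a global isometry \cite[Chapter VI, \S6]{KN}. So $\wi M_1$ and $\wi M_2$ are isometric. If their isometry group is discrete, then $\Gamma_1$ and $\Gamma_2$ have finite index in it, and the manifolds are commensurable.

\smallskip
Let $N$ be the component of $\cG$ containing the germs of $g$. It is a Riemannian covering of both $M_1$ and $M_2$, possibly of infinite degree. We claim that its geodesic flow has a non-zero, finite, absolutely continuous invariant measure on $TN$.

Put $v_h:=h^{-n/2}u_h$. Along a subsequence of the one defining $m$, the $v_h$ have a semiclassical defect measure $\fm$ on $T^*M_1\times T^*M_2$. Since $\Box v_h=0$, it is invariant under the Hamiltonian flow of $|\xi|^2-|\eta|^2$ \cite[Chapter 5]{Zw}. After changing $\eta$ into $-\eta$ and identifying covectors with vectors, this flow is the geodesic flow of $M_1\times M_2$, up to its speed. The $v_h$ are localized at frequencies of order $1/h$. Hence the projection of $\fm$ on $M_1\times M_2$ is the limit of $|v_h|^2\,dy\,dz$, which dominates $\eps^2m$.

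So $\fm$ charges the set $Y$ of the vectors based on the graph of $g$. Along each orbit, only countably many of the times spent in $Y$ are isolated. By invariance and Fubini's theorem, for $\fm$-almost every vector of $Y$ the time $0$ is not isolated among them. Such a vector is tangent to the graph. Thus $\fm$ charges the image of the natural map $\iota:TN\to T(M_1\times M_2)$. This map commutes with the geodesic flows. It is one-to-one outside an invariant null set, because distinct germs differ almost everywhere.

It remains to check absolute continuity. In a chart of $M_2$, with a cut-off function $\chi$, let
\[
\widehat v_h(y,\eta):=h^{-n/2}\int e^{-iz\cdot\eta/h}\chi(z)\,v_h(y,z)\,dz.
\]
By \eqref{sizes} and the Hausdorff--Young inequality, $\|\widehat v_h(y,\cdot)\|_{p'}\leq C$, where $p'>2$ is the conjugate exponent. So the limit of the measures $|\widehat v_h|^2\,dy\,d\eta$ is absolutely continuous. This limit is the image in the variables $(y,\eta)$ of $\fm$, weighted by $\chi^2$ and by a smooth positive density. As $(y,\eta)$ are local coordinates on $TN$, the images by $\iota$ of null sets are $\fm$-null. Pulling $\fm$ back by $\iota$ proves the claim.

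\smallskip
Suppose finally that $\wi M_1$ is a symmetric space of non-compact type. Let $\mathsf G$ be the identity component of its isometry group. Replacing $N$ by a finite covering, write $N=\Gamma'\backslash\wi M_1$ with $\Gamma'\subset\mathsf G$. Almost every tangent vector of $N$ is of the form $x\cdot X$, with $x\in\Gamma'\backslash\mathsf G$ and $X$ in a fixed open Weyl chamber. The geodesic flow acts by $x\mapsto x\exp(tX)$.

Let $w$ be the density given by the claim. For some $X$, the function $x\mapsto w(x\cdot X)^{1/2}$ is a non-zero element of $L^2(\Gamma'\backslash\mathsf G)$ fixed by $\exp X$. By Mautner's lemma it is also fixed by the subgroups contracted by $\exp X$ and by $\exp(-X)$. These generate $\mathsf G$, since $X$ is regular and $\mathsf G$ has no compact factor. So the function is constant, $N$ has finite volume, and $N$ is a common finite covering of $M_1$ and $M_2$.
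\finp

\begin{thebibliography}{99}

\bibitem{ABE}
W.~Arendt, M.~Biegert and A.~F.~M. ter Elst.
Diffusion determines the manifold.
{\em J. Reine Angew. Math.}, 667:1--25, 2012. arXiv:0806.0437.

\bibitem{As}
L.~\'Asgeirsson.
\"Uber eine Mittelwertseigenschaft von L\"osungen homogener linearer partieller Differentialgleichungen 2.~Ordnung mit konstanten Koeffizienten.
{\em Math. Ann.}, 113:321--346, 1937.

\bibitem{BH}
D.~Bakry and N.~Huet.
The hypergroup property and representation of Markov kernels.
In {\em S\'eminaire de probabilit\'es XLI}, Lecture Notes in Math. 1934, pages 295--347. Springer, 2008.

\bibitem{Be}
P.~B\'erard.
Transplantation et isospectralit\'e I.
{\em Math. Ann.}, 292:547--559, 1992.

\bibitem{DF}
P.~Diaconis and J.~A. Fill.
Strong stationary times via a new form of duality.
{\em Ann. Probab.}, 18:1483--1522, 1990.

\bibitem{Go}
C.~S. Gordon.
Isospectral closed Riemannian manifolds which are not locally isometric.
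{\em J. Differential Geom.}, 37:639--649, 1993.

\bibitem{Ka}
N.~J. Kalton.
The endomorphisms of $L_p$ $(0\leq p\leq1)$.
{\em Indiana Univ. Math. J.}, 27:353--381, 1978.

\bibitem{KN}
S.~Kobayashi and K.~Nomizu.
{\em Foundations of differential geometry, Vol.~I}.
Interscience, 1963.

\bibitem{LSV}
A.~Lubotzky, B.~Samuels and U.~Vishne.
Division algebras and noncommensurable isospectral manifolds.
{\em Duke Math. J.}, 135:361--379, 2006.

\bibitem{Mar}
G.~A. Margulis.
{\em Discrete subgroups of semisimple Lie groups}.
Springer, 1991.

\bibitem{Mat}
P.~Mattila.
{\em Geometry of sets and measures in Euclidean spaces}.
Cambridge University Press, 1995.

\bibitem{M2}
L.~Miclo.
On the Markovian similarity.
In {\em S\'eminaire de probabilit\'es XLIX}, Lecture Notes in Math. 2215. Springer, 2018.

\bibitem{M1}
L.~Miclo.
On the Markov commutator.
{\em Bull. Sci. Math.}, 2019. arXiv:1505.02540.

\bibitem{Pe}
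H.~Pesce.
Une r\'eciproque g\'en\'erique du th\'eor\`eme de Sunada.
{\em Compositio Math.}, 109:357--365, 1997.

\bibitem{Pr}
D.~Preiss.
Geometry of measures in $\RR^n$: distribution, rectifiability, and densities.
{\em Ann. of Math. (2)}, 125:537--643, 1987.

\bibitem{Sc}
D.~Schueth.
Continuous families of isospectral metrics on simply connected manifolds.
{\em Ann. of Math. (2)}, 149:287--308, 1999.

\bibitem{So}
C.~D. Sogge.
{\em Hangzhou lectures on eigenfunctions of the Laplacian}.
Princeton University Press, 2014.

\bibitem{Su}
T.~Sunada.
Riemannian coverings and isospectral manifolds.
{\em Ann. of Math. (2)}, 121:169--186, 1985.

\bibitem{Ze}
S.~Zelditch.
Isospectrality in the FIO category.
{\em J. Differential Geom.}, 35:689--710, 1992.

\bibitem{Zw}
M.~Zworski.
{\em Semiclassical analysis}.
American Mathematical Society, 2012.

\end{thebibliography}
\end{document}
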